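\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\tbif}{T_{\mathrm{bif}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}

\title{Quasi-periodic cocycles, bifurcation currents, and the density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an analytic cocycle over a Diophantine translation of a torus of arbitrary dimension. We study the Laplacian of its Lyapunov exponent. When the phase is the parameter, we show, by the method that Deroin and Dujardin introduced for M\"obius groups, that a gap in the Lyapunov spectrum is dominated exactly when this Laplacian vanishes. This extends to several frequencies the regularity criterion of Avila and of Avila, Jitomirskaya and Sadel.

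When the parameter is the energy of a Schr\"odinger operator, the Laplacian is the density of states. We prove that it is absolutely continuous wherever the exponent is positive, for every analytic potential and every Diophantine frequency vector. This answers a question of Eliasson.
\end{abstract}

\maketitle

\section{Introduction}

In a holomorphic family of dynamical systems, the Lyapunov exponent is often a plurisubharmonic (psh) function of the parameter, and its Laplacian detects the places where the dynamics changes. DeMarco \cite{demarco} proved this for rational maps, and Deroin and Dujardin \cite{dd} for groups of M\"obius transformations. The first aim of this paper is to bring the method of \cite{dd} to quasi-periodic cocycles with several frequencies.

\medskip

We start by recalling that method. Applying a product of $n$ random matrices to a fixed point of the sphere gives a graph over parameter space. The average volume of these graphs grows at most linearly, at a rate given by the Laplacian of the exponent. On the other hand, the process converges much faster than the volume grows, so the finite-time exponents are within $O(1/n)$ of their limit. Where the Laplacian vanishes, the volumes are therefore \emph{bounded}, and compactness produces holomorphic invariant graphs. Stability follows once one knows that they do not collide with the graphs of the reversed walk.

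\medskip

We now describe our setting. Let $\T^d=\R^d/\Z^d$ with $d\geq1$. We fix a \emph{Diophantine} vector $\alpha$, meaning that $\mathrm{dist}(k\cdot\alpha,\Z)\geq\gamma\abs k^{-\tau}$ for some $\gamma,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. A \emph{cocycle} is a real analytic map $A:\T^d\to\mathrm{GL}(m,\C)$, with iterates
$$A_n(x)=A(x+(n-1)\alpha)\cdots A(x).$$
For small $\e\in\R^d$, the cocycle $A(\cdot+i\e)$ has Lyapunov exponents $L_1(\e)\geq\dots\geq L_m(\e)$. We say that $A$ is \emph{$k$-dominated} if there are a continuous invariant splitting $\C^m=E^u\oplus E^s$ over $\T^d$, with $\dim E^u=k$, and an integer $n$, such that $A_n$ expands each unit vector of $E^u$ strictly more than each unit vector of $E^s$.

Our first result says that domination can be read off the exponents.

\begin{theo}\label{theo:dom}
Let $\alpha\in\R^d$ be Diophantine and $1\leq k<m$. A cocycle is $k$-dominated if and only if $L_k(0)>L_{k+1}(0)$ and $L_1+\dots+L_k$ is affine near $\e=0$.
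\end{theo}

For $d=1$ and any irrational $\alpha$, this is due to Avila \cite{avila} in $\mathrm{SL}(2,\C)$ and to Avila, Jitomirskaya and Sadel \cite{ajs} in general. It is one of the foundations of the global theory of one-frequency operators, and its resemblance to the stability theorem for M\"obius groups was noted in \cite{dd}. The one-frequency proofs rely on the fact that a gap becomes dominated for almost every small $\e$. For $d\geq2$ that approach is not available: Duarte and Klein \cite{dk2} found whole homotopy classes of cocycles without any dominated splitting. To our knowledge Theorem \ref{theo:dom} was not known for any $d\geq2$.

\medskip

The main examples come from the Schr\"odinger operators
$$(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n)$$
on $\ell^2(\Z)$, where $v:\T^d\to\R$ is real analytic. The cocycle at energy $E$ is $A^E=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$. Its top exponent $L(E,\e)$ is even in $\e$ for real $E$, and we write $L(E)=L(E,0)$. By Johnson's theorem \cite{johnson}, $E$ lies outside the spectrum exactly when $A^E$ is dominated. So Theorem \ref{theo:dom} shows that an energy with $L(E)>0$ lies outside the spectrum if and only if $L(E,\cdot)$ is constant near $0$.

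The second part of the paper concerns the Laplacian of $L$ in the energy variable. By the Thouless formula this is, up to a constant, the \emph{density of states} $N$, the average over $x$ of the spectral measure of $H_x$ at the basis vector $e_0$.

\begin{theo}\label{theo:ac}
Let $\alpha\in\R^d$ be Diophantine and $v:\T^d\to\R$ be real analytic. Then $N$ is absolutely continuous on the set $\{E:\ L(E)>0\}$.
\end{theo}

If $v$ is non-constant and $\abs\lambda\geq\lambda_0(v)$, the exponent of the potential $\lambda v$ is positive at all energies \cite{bourgain-pos}. Hence \emph{at large coupling the density of states is absolutely continuous for every Diophantine $\alpha$}. This answers a question raised by Eliasson in 2002 (see the account in \cite{wxyz}).

The earlier results that we know of restrict the frequency or the potential. Goldstein and Schlag \cite{gs2} obtained Theorem \ref{theo:ac} for $d=1$ and almost every $\alpha$. Their exceptional set is not explicit, because it comes from the elimination of double resonances. For a prescribed frequency, Avila and Damanik \cite{ad} treated the non-critical almost Mathieu operator, Wang, Xu, You and Zhou \cite{wxyz} treated large trigonometric polynomials, and Ge and Jitomirskaya \cite{gj} treated one-frequency operators of type I.

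The proof compares complexity with speed of convergence. At time $n$ the eigenvalue locus has degree polynomial in $n$, yet it determines $N$ down to a stretched exponential scale. A Sard-type estimate completes the argument, and no resonance has to be eliminated.

\medskip

The argument for Theorem \ref{theo:ac} also works on lattices of higher dimension. Let $\ell:\Z^b\to\T^d$ be a homomorphism. Consider $H_x=\Delta+v(x+\ell(j))$ on $\ell^2(\Z^b)$, with $v$ real analytic, and define $N$ as above. Let $G_n(x,E)$ be the resolvent of the restriction of $H_x$ to $[-n,n]^b$.

\begin{theo}\label{theo:lattice}
Let $I$ be a compact interval. Suppose that there are $\sigma,c>0$ and $n_0$ such that, for all $E\in I$ and $n\geq n_0$, the inequalities
\begin{equation}\label{eq:green}
\norm{G_n(x,E)}\leq e^{n^{1-\sigma}},\qquad \abs{G_n(x,E)(0,j)}\leq e^{-cn}\quad\text{for }\abs j_\infty=n
\end{equation}
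hold outside a set of phases of measure at most $e^{-n^\sigma}$. Then $N$ is absolutely continuous in the interior of $I$.
\end{theo}

The hypothesis is the usual large deviation theorem for Green's functions. It is known at large coupling, for non-degenerate $v$ and frequencies outside a set of small measure \cite{bgs2,bourgain-zd,jls}.

Two further debts should be stated. The rate of convergence in \S\ref{subs:speed} and the modulus of continuity in Lemma \ref{lem:modulus} go back to Goldstein and Schlag \cite{gs1}; we prove the versions that we need. Playing semi-algebraic complexity against large deviations is a technique of Bourgain and Goldstein \cite{bg,bourgain-book}, and the bound on near-critical values is of the kind introduced by Yomdin \cite{yomdin}.

\medskip

The paper is organized as follows. Section \ref{sec:prel} collects the background and establishes the speed of convergence of the exponent. In Section \ref{sec:bif} we define the bifurcation current, interpret it geometrically and prove Theorem \ref{theo:dom}. Section \ref{sec:dos} contains the proofs of Theorems \ref{theo:ac} and \ref{theo:lattice}, and Section \ref{sec:further} lists some questions. An estimate from real algebraic geometry is deferred to Appendix \ref{app}.

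\section{Preliminaries}\label{sec:prel}

The constants $C$, $c$ and $\sigma$ are positive and may change from line to line. They never depend on $n$, and we always take $\sigma<1$.

\subsection{Analytic cocycles}
For an open set $U\subset\R^d$, the \emph{tube} over $U$ is $\T^d+iU\subset\C^d/\Z^d$. A \emph{compact family} is a set of cocycles $B$ that extend holomorphically to a fixed tube around $\T^d$, with $B^{\pm1}$ uniformly bounded there, and that is compact for uniform convergence on this tube. We put
$$\Lambda_n(B)=\int_{\T^d}\log\norm{B_n(x)}\,dx.$$
This sequence is subadditive, and $\Lambda_n/n$ decreases to $L_1$ along the powers of $2$.

We use the following known results; see \cite{bg,gs1,bourgain-book} for Schr\"odinger cocycles and \cite[Chapter 6]{dk1} for the general case. (Complex matrices can be viewed as real matrices of twice the size.)

\begin{thm}\label{thm:ldt}
Let $\alpha$ be Diophantine and $\mathcal K$ be a compact family. The Lyapunov exponents are continuous on $\mathcal K$. Moreover, there are $\sigma>0$ and $n_0$ such that for $B\in\mathcal K$ and $n\geq n_0$,
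$$\mathrm{Leb}\left\{x:\ \big|\log\norm{B_n(x)}-\Lambda_n(B)\big|>n^{1-\sigma}\right\}\leq e^{-n^\sigma}.$$
\end{thm}

By Dini's theorem and subadditivity, $\Lambda_n/n\to L_1$ uniformly on $\mathcal K$.

The top two exponents of $\wedge^kA$ are $L_1+\dots+L_k$ and $L_1+\dots+L_{k-1}+L_{k+1}$. Also, $A$ is $k$-dominated if and only if $\wedge^kA$ is $1$-dominated \cite{bochi-gourmelon}. It therefore suffices to prove Theorem \ref{theo:dom} for $k=1$, and from now on ``dominated'' means $1$-dominated.

Collisions will be excluded by the next lemma.

\begin{lem}\label{lem:invariant}
Let $U$ be connected. A proper closed analytic subset of $\T^d+iU$ that is invariant under translation by $\alpha$ is empty.
\end{lem}

\begin{proof}
The multiples of $\alpha$ are dense in $\T^d$. So if the set contains $z$, it contains $z+\T^d$. A holomorphic function vanishing on an open piece of this real torus vanishes identically nearby, so the set is not proper.
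\end{proof}

\subsection{Speed of convergence}\label{subs:speed}
The following proposition replaces the $O(1/n)$ estimate that \cite{dd} derives from the spectral gap of the transition operator.

\begin{prop}\label{prop:speed}
Let $\mathcal K$ be a compact family on which $L_1>L_2$. There is a bounded function $D$ on $\mathcal K$ such that, uniformly in $B\in\mathcal K$,
$$\Lambda_n(B)=nL_1(B)+D(B)+O\big(e^{-n^\sigma}\big).$$
\end{prop}

\begin{proof}
For an invertible matrix $P$, put $\kappa(P)=\norm{\wedge^2P}/\norm P^2$. The singular value decomposition gives unit vectors $u(P)$ and $s(P)$ with $P=\norm P\,\big(u(P)s(P)^*+O(\kappa(P))\big)$. Hence
\begin{equation}\label{eq:angle}
\frac{\norm{QP}}{\norm Q\norm P}=\abs{s(Q)^*u(P)}+O\big(\kappa(P)+\kappa(Q)\big).
\end{equation}
If $R^{\pm1}$ is bounded, the lines spanned by $u(PR)$ and $u(P)$ are at distance $O(\kappa(P))$. This is seen by applying $PR$ to $s(PR)$. Likewise the lines spanned by $s(RQ)$ and $s(Q)$ are at distance $O(\kappa(Q))$.

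Now define
$$d_{a,b}(x)=\log\norm{B_a(x-a\alpha)}+\log\norm{B_b(x)}-\log\norm{B_{a+b}(x-a\alpha)},$$
so that $0\leq d_{a,b}\leq C(a+b)$. Choose $g>0$ with $L_1-L_2\geq4g$ on $\mathcal K$, and apply Theorem \ref{thm:ldt} to $B$ and $\wedge^2B$. For large $n$, outside a set of measure $Ce^{-n^\sigma}$, we have $d_{n,n}(x)\leq gn$, and the matrices $B_a(x-a\alpha)$ and $B_a(x)$ with $a\in\{n,n+1\}$ satisfy $\kappa\leq e^{-3gn}$. By \eqref{eq:angle} and the remarks following it, for these $x$,
$$\abs{e^{-d_{n+1,n+1}}-e^{-d_{n,n}}}\leq Ce^{-3gn},\qquad\text{whence}\qquad\abs{d_{n+1,n+1}-d_{n,n}}\leq Ce^{-2gn}.$$

Put $D_n=\int d_{n,n}=2\Lambda_n-\Lambda_{2n}$. Integrating, we get $\abs{D_{n+1}-D_n}\leq Cne^{-n^\sigma}$. After decreasing $\sigma$, this gives $D_n=D+O(e^{-n^\sigma})$ with $D$ bounded. Finally, telescoping along the scales $2^jn$ yields
$$\Lambda_n-nL_1=\sum_{j\geq0}2^{-j-1}D_{2^jn},$$
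and the result follows.
\end{proof}

\section{The bifurcation current}\label{sec:bif}

In this section $U\subset\R^d$ is a ball, and $A$ is holomorphic and invertible on the tube $\Omega=\T^d+iU$. We write $\Lambda_n(\e)$ for $\Lambda_n(A(\cdot+i\e))$.

\subsection{Definition}
The function $z\mapsto\Lambda_n(\im z)$ is an average of translates of the psh function $\log\norm{A_n}$. Thus $z\mapsto L_1(\im z)$ is psh on $\Omega$; equivalently, $L_1$ is convex.

\begin{defi}
The \emph{bifurcation current} of $A$ is $\tbif=dd^c\big(L_1(\im z)\big)$.
\end{defi}

It is invariant under real translations, and it vanishes over a ball exactly when $L_1$ is affine there.

\begin{prop}\label{prop:easy}
If $A(\cdot+i\e_0)$ is dominated, then $L_1(\e_0)>L_2(\e_0)$ and $\tbif$ vanishes near $\T^d+i\e_0$.
\end{prop}

\begin{proof}
The inequality is clear. By the cone field criterion \cite{bochi-gourmelon}, the splitting extends to a continuous dominated splitting over a small tube around $\T^d+i\e_0$. Fix $z_0$ in this tube. Let $u$ be a unit vector of $E^u(z_0)$, and let $\xi_n$ be a unit linear form with kernel $E^s(z_0+n\alpha)$.

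By uniform continuity of the splitting, $\abs{\xi_n(A_n(z)u)}$ is comparable to $\norm{A_n(z)}$, uniformly for $z$ near $z_0$ and $n$ large. So the functions $\frac1n\log\abs{\xi_n(A_n(z)u)}$ are pluriharmonic and uniformly bounded near $z_0$. They converge almost everywhere to $L_1(\im z)$, which is therefore pluriharmonic.
\end{proof}

\subsection{Geometric interpretation}
For a unit vector $u\in\C^m$, consider the holomorphic map
$$F_{n,u}(z)=A_n(z-n\alpha)u,$$
and the induced map $[F_{n,u}]:\Omega\to\mathbb P^{m-1}$. For a non-negative function $\theta\in C_c^\infty(U)$, we define
$$V_n(u)=\int_\Omega\theta(\im z)\,\Delta\log\norm{F_{n,u}}\ \geq 0.$$
This is a weighted mass of the pull-back of the Fubini--Study form. When $d=1$, it measures the part of the area of the graph of $[F_{n,u}]$ that comes from the factor $\mathbb P^{m-1}$.

\begin{prop}\label{prop:volume}
Assume that $L_1>L_2$ on $U$. If $du$ is the uniform probability measure on the unit sphere, then
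$$\int V_n(u)\,du=n\int_U\theta\,\Delta L_1+O(1).$$
\end{prop}

\begin{proof}
For any invertible matrix $P$ we have $\int\log\norm{Pu}du=\log\norm P+O(1)$, with a constant depending only on $m$. Integration by parts then gives
$$\int V_n(u)\,du=\int_U\Lambda_n(\e)\,\Delta\theta(\e)\,d\e+O(1).$$
By Proposition \ref{prop:speed}, $\Lambda_n=nL_1+O(1)$ on the support of $\theta$.
\end{proof}

\subsection{The support of $\tbif$}
Theorem \ref{theo:dom} follows from Proposition \ref{prop:easy} and the next result, because $L_1>L_2$ is an open condition on $\e$.

\begin{thm}\label{thm:support}
Assume that $L_1>L_2$ on $U$. Then the support of $\tbif$ is the union of the tori $\T^d+i\e$ over which $A$ is not dominated.
\end{thm}

\begin{proof}
One inclusion is Proposition \ref{prop:easy}. For the other, we may shrink $U$ and assume that $L_1$ is affine on $U$. We must show that $A$ is dominated over every torus in $\Omega$.

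By the Oseledets theorem, for almost every $z\in\Omega$ there is an invariant splitting $\C^m=E^u(z)\oplus E^s(z)$, where $E^u$ is the line with exponent $L_1(\im z)$. In the notation of \S\ref{subs:speed},
$$E^u(z)=\lim_n\ \C\, u\big(A_n(z-n\alpha)\big),\qquad E^s(z)=\lim_n\ s\big(A_n(z)\big)^\perp.$$

\medskip\noindent{\bf Step 1.} The map $E^u$ agrees almost everywhere with a meromorphic map.

\medskip
For almost every $z$, the ratio $\kappa(A_n(z-n\alpha))$ decays exponentially. By the Borel--Cantelli lemma, for almost every $u$ we have $\abs{s(A_n(z-n\alpha))^*u}\geq n^{-2}$ for all large $n$. By Fubini's theorem, for almost every $u$,
\begin{equation}\label{eq:cv}
[F_{n,u}(z)]\longrightarrow E^u(z)\quad\text{for almost every }z.
\end{equation}

Fix a small ball $\mathcal B\Subset\Omega$, and choose $\theta$ with $\theta(\im z)=1$ on $\mathcal B$. Since $\Delta L_1=0$, Proposition \ref{prop:volume} shows that $\int V_n(u)du$ is bounded. By Fatou's lemma there is a vector $u$ satisfying \eqref{eq:cv} for which $V_n(u)$ is bounded along a subsequence. Along it, the psh functions $w_n=\log\norm{F_{n,u}}$ have $dd^cw_n$ of bounded mass in $\mathcal B$.

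On a smaller concentric ball, there are then holomorphic functions $h_n$ such that $w_n-\re h_n$ is bounded in $L^1$. To see this, let $p_n$ be the Newtonian potential of $\Delta w_n|_{\mathcal B}$, which is bounded in $L^1(\mathcal B)$. The closed forms $dd^c(w_n-p_n)$ have harmonic coefficients and are bounded as distributions, so they are bounded in every $C^k$ norm on a smaller ball. By the $dd^c$-lemma they equal $dd^cq_n$ with $q_n$ uniformly bounded. Then $w_n-p_n-q_n$ is pluriharmonic, as required.

Put $\Phi_n=e^{-h_n}F_{n,u}$. The psh functions $\log\norm{\Phi_n}$ are bounded in $L^1$, hence locally bounded from above. By Montel's theorem, a subsequence of $\Phi_n$ converges to a holomorphic map $\Phi$. The $L^1$ bound shows that $\Phi\not\equiv0$, and \eqref{eq:cv} gives $E^u=[\Phi]$ almost everywhere. These local meromorphic maps agree on overlaps, so they define a meromorphic map on $\Omega$.

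\medskip\noindent{\bf Step 2.} The maps $E^u$ and $E^s$ are holomorphic and never collide.

\medskip
Consider the reversed cocycle $\check A(z)={}^tA(z-\alpha)$ over the translation by $-\alpha$. Its iterates are the matrices ${}^tA_n(z-n\alpha)$. It thus has the same exponents as $A$, and its top Oseledets line is the annihilator of $E^s$. By Step 1, $E^s$ is also meromorphic.

The relation $A(z)E^u(z)=E^u(z+\alpha)$ holds almost everywhere, hence as an identity between meromorphic maps. Since $A$ is invertible, the indeterminacy set of $E^u$ is invariant under translation by $\alpha$. By Lemma \ref{lem:invariant} it is empty. The same holds for $E^s$.

The collision set $\{z:E^u(z)\subset E^s(z)\}$ is analytic and invariant, and it has measure zero. So it is empty too.

\medskip\noindent{\bf Step 3.} The splitting is dominated.

\medskip
The exponent of $E^u$ over $\T^d+i\e$ is the integral of the continuous function $\log\norm{A|_{E^u}}$, so it is continuous in $\e$. It equals $L_1(\e)$ for almost every $\e$, hence for all $\e$. The top exponent of $E^s$ is then $L_2(\e)$.

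The translation is uniquely ergodic. Therefore $\frac1n\log\norm{A_n|_{E^u}}$ converges to $L_1(\e)$ uniformly on the torus, while $\limsup_n\max\frac1n\log\norm{A_n|_{E^s}}\leq L_2(\e)$ by \cite{furman}. As $L_1(\e)>L_2(\e)$, the splitting is dominated.
\end{proof}

\section{The density of states}\label{sec:dos}

We write $\mathsf P_\delta(t)=\delta/(\pi(t^2+\delta^2))$ for the Poisson kernel. If $G(x,\zeta)=\langle e_0,(\zeta-H_x)^{-1}e_0\rangle$, then
\begin{equation}\label{eq:poisson}
N*\mathsf P_\delta(E)=-\frac1\pi\int\im G(x,E+i\delta)\,dx.
\end{equation}

\subsection{A general criterion}
A \emph{matrix of complexity $R\geq2$} is a real symmetric matrix $M(x)$, of size at most $R$, whose entries are trigonometric polynomials on $\T^d$ of degree at most $R$. We denote by $N_M$ the average over $x$ of its spectral measure at a distinguished basis vector $e_0$.

\begin{thm}\label{thm:criterion}
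Let $N$ be a probability measure on $\R$ and $I$ be a compact interval. Suppose that there are $C,\sigma>0$ and, for all large $n$, matrices $M_n$ of complexity $n^C$, such that for all $E\in I$ and $0<\delta\leq1/2$:
\begin{enumerate}[i.]
\item $N([E-\delta,E+\delta])\leq C\exp(-\abs{\log\delta}^\sigma)$;
\item $\abs{N*\mathsf P_\delta(E)-N_{M_n}*\mathsf P_\delta(E)}\leq C\delta^{-5}e^{-n^\sigma}$.
\end{enumerate}
Then $N$ is absolutely continuous in the interior of $I$.
\end{thm}

\begin{proof}
Add to $M_n$ a suitable multiple, of norm at most $e^{-n}$, of a diagonal matrix with distinct entries. This preserves \emph{ii.}, and lets us assume that $M_n(x)$ has simple spectrum for some $x$.

Fix a compact interval $J$ in the interior of $I$ and a large integer $j$. We set
$$\delta=2^{-j},\qquad\eta=\delta^{1/2},\qquad n=\lceil j^{2/\sigma}\rceil.$$
Thus $n$ is polynomial in $j$, and the error in \emph{ii.} is at most $\delta$ at all scales between $\delta/2$ and $1/2$. We now split $N_{M_n}=N'+N''$ according to Proposition \ref{prop:algebraic}, with this value of $\eta$.

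The measure $N'$ has a density $f$ with $\norm f_{L^1}\leq1$ and total variation at most $W=n^C/\eta$. Hence
$$\norm{f-f(\cdot-t)}_{L^1}\leq\min(2,W\abs t)\leq(2W\abs t)^{1/2}.$$
Integrating against the Poisson kernels, we obtain
\begin{equation}\label{eq:good}
\norm{N'*\mathsf P_\delta-N'*\mathsf P_{\delta/2}}_{L^1(\R)}\leq C(W\delta)^{1/2}\leq n^C\delta^{1/4}.
\end{equation}

Next we bound the mass of $N''$. Let $r=2d\eta$ and $E\in I$. By \emph{ii.} and then \emph{i.},
\begin{align*}
N_{M_n}([E-r,E+r])&\leq2\pi r\,N_{M_n}*\mathsf P_r(E)\leq2\pi r\,N*\mathsf P_r(E)+C\delta\\
&\leq2N([E-\sqrt r,E+\sqrt r])+2r+C\delta\leq Ce^{-cj^\sigma}.
\end{align*}
Up to an arbitrarily small mass, $N''|_I$ is carried by $n^C$ such intervals. So $N''(I)\leq n^Ce^{-cj^\sigma}$. The mass outside $I$ contributes $O(\delta)$ to $N''*\mathsf P_\delta$ on $J$, and therefore
\begin{equation}\label{eq:bad}
\norm{N''*\mathsf P_\delta}_{L^1(J)}+\norm{N''*\mathsf P_{\delta/2}}_{L^1(J)}\leq n^Ce^{-cj^\sigma}+C\delta.
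\end{equation}

Combining \emph{ii.}, \eqref{eq:good} and \eqref{eq:bad}, we find
$$\norm{N*\mathsf P_{2^{-j}}-N*\mathsf P_{2^{-j-1}}}_{L^1(J)}\leq j^Ce^{-cj^\sigma}.$$
This is summable, so $N*\mathsf P_{2^{-j}}$ converges in $L^1(J)$. It also converges weakly to $N$, which is thus absolutely continuous in the interior of $J$.
\end{proof}

\subsection{Operators on the line}
We prove Theorem \ref{theo:ac}. The set $\{L>0\}$ is open, so it is enough to verify the criterion on an arbitrary compact interval $I$ contained in it.

\begin{lem}\label{lem:modulus}
Condition {i.} holds on $I$.
\end{lem}

\begin{proof}
The Thouless formula $L(\zeta)=\int\log\abs{\zeta-t}\,dN(t)$ is valid for all $\zeta\in\C$ \cite{craig-simon}. It gives
$$L(E+i\delta)-L(E)=\frac12\int\log\Big(1+\frac{\delta^2}{(E-t)^2}\Big)dN(t)\geq\frac{\log2}2\,N([E-\delta,E+\delta]).$$
In particular $L>0$ on $I+i[0,1]$, and Proposition \ref{prop:speed} applies to the corresponding cocycles $A^\zeta$. Hence $L=\Lambda_{n+1}-\Lambda_n+O(e^{-n^\sigma})$ on that set. Since $\Lambda_n$ is $C^n$-Lipschitz in $\zeta$, we obtain
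$$L(E+i\delta)-L(E)\leq C^n\delta+Ce^{-n^\sigma}.$$
Take $n=\lfloor c\abs{\log\delta}\rfloor$ with $c$ small, and decrease $\sigma$.
\end{proof}

Let $v_n$ be the sum of the Fourier modes of $v$ with $\abs k\leq n$, so that $\norm{v-v_n}_\infty\leq Ce^{-cn}$. Let $M_n(x)$ be the restriction to $[-n,n]$ of the operator with potential $v_n(x+j\alpha)$. It has complexity $2n+1$.

\begin{lem}\label{lem:approx}
Condition {ii.} holds on $I$ for these matrices.
\end{lem}

\begin{proof}
Put $\zeta=E+i\delta$. Replacing $v_n$ by $v$ changes resolvents at $\zeta$ by at most $C\delta^{-2}e^{-cn}$, so we may compute with $v$. We have
$$G=\frac1{\zeta-v(x)-W^+-W^-},$$
where $W^\pm$ are the diagonal resolvent entries at the sites $\pm1$ for the two half-lines. The resolvent entry $G^{(n)}$ of the box $[-n,n]$ is given by the same formula, with the entries $W_n^\pm$ of the boxes $[1,n]$ and $[-n,-1]$. Consequently
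\begin{equation}\label{eq:schur}
|G-G^{(n)}|\leq\delta^{-2}\big(|W^+-W_n^+|+|W^--W_n^-|\big).
\end{equation}

Let $q(\zeta)=\det(\zeta-H_x|_{[1,n]})$. The $(1,n)$ entry of the resolvent of the box $[1,n]$ is $1/q(\zeta)$. The resolvent identity therefore gives
$$|W^+-W_n^+|\leq\frac1{\delta\abs{q(\zeta)}}.$$

Up to sign, the entries of $A_n^\zeta(x+\alpha)$ are the characteristic polynomials of the boxes $[1,n]$, $[1,n-1]$, $[2,n]$ and $[2,n-1]$. Removing an endpoint from a box multiplies the characteristic polynomial by a diagonal resolvent entry, which has modulus at most $1/\delta$. Moreover these polynomials have real roots, so their moduli at $\zeta$ are at least their moduli at $E$. It follows that
$$\abs{q(\zeta)}\geq c\,\delta^2\norm{A_n^E(x+\alpha)}.$$

By Theorem \ref{thm:ldt}, the last norm exceeds $e^{cn}$ outside a set of measure $e^{-n^\sigma}$. The same argument applies to $W^-$. So \eqref{eq:schur} is at most $C\delta^{-5}e^{-cn}$ outside a set of measure $2e^{-n^\sigma}$. On that set we use $|G-G^{(n)}|\leq2/\delta$, and we conclude by \eqref{eq:poisson}.
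\end{proof}

Theorem \ref{theo:ac} now follows from Theorem \ref{thm:criterion}. \qed

\subsection{Lattices of higher dimension}
We prove Theorem \ref{theo:lattice}. Let $M_n$ be the restriction to $[-n,n]^b$ of the operator with $v$ replaced by $v_n$. It has complexity $n^C$, and as before the replacement costs only $C\delta^{-2}e^{-cn}$. For $\zeta=E+i\delta$, the resolvent identity gives
\begin{equation}\label{eq:boundary}
\abs{G(x,\zeta)-G_n(x,\zeta)(0,0)}\leq\frac C\delta\sum_{\abs j_\infty=n}\abs{G_n(x,\zeta)(0,j)}.
\end{equation}

To check \emph{i.}, let $\delta$ be small and take $n=\lfloor\abs{\log\delta}\rfloor$. If \eqref{eq:green} holds at $(x,E)$, then
$$\norm{G_n(x,\zeta)-G_n(x,E)}\leq2\delta e^{2n^{1-\sigma}}\leq e^{-n/2},$$
and \eqref{eq:boundary} yields $\delta\abs{G(x,\zeta)}\leq Ce^{-cn}$. For the other phases we have $\delta\abs G\leq1$. Hence
$$N([E-\delta,E+\delta])\leq2\delta\int\abs{G(x,\zeta)}dx\leq Ce^{-n^\sigma},$$
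which is \emph{i.}

To check \emph{ii.}, note that $I$ has mass at least some $c_0>0$ for the probability measure $\mathsf P_\delta(E-t)dt$, uniformly for $E\in I$ and $\delta\leq1/2$. We use Fubini's theorem and Markov's inequality. Outside a set of phases of measure $Ce^{-n^\sigma}$, the energies $t\in I$ at which \eqref{eq:green} holds have mass at least $c_0/2$.

Fix such a phase and a site $j$ with $\abs j_\infty=n$, and put $g=G_n(x,\cdot)(0,j)$. This is a rational function with real poles, so
$$\log\abs{g(\zeta)}\leq\int\log\abs{g(t)}\,\mathsf P_\delta(E-t)\,dt.$$
We have $\abs{g(t)}\leq\sum_a\abs{t-E_a}^{-1}$, where the $E_a$ are the $(2n+1)^b$ eigenvalues of the box. By Jensen's inequality,
$$\int\log^+\abs g\,\mathsf P_\delta(E-t)\,dt\leq2\log\int\big(1+\abs g^{1/2}\big)\mathsf P_\delta(E-t)\,dt\leq\log\frac{Cn^{2b}}\delta.$$
The energies satisfying \eqref{eq:green} contribute at most $-c\,c_0n/2$ to the integral of $\log\abs g$. Thus $\abs{g(\zeta)}\leq C\delta^{-1}e^{-cn}$ with a new constant $c$. Inserting this in \eqref{eq:boundary}, and using the bound $2/\delta$ for the exceptional phases, we obtain \emph{ii.} Theorem \ref{thm:criterion} completes the proof. \qed

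\section{Further comments}\label{sec:further}

\subsection{The role of complexity}
Theorem \ref{thm:criterion} gives nothing for random potentials, where the number of configurations in a box is exponential in its size. This is consistent with the fact that the Anderson--Bernoulli model has a singular density of states at large coupling \cite{mm}, although its exponent is positive and H\"older continuous.

\subsection{Open questions}

\subsubsection{}
Our proofs use the Diophantine condition through Theorem \ref{thm:ldt}. For $d=1$, Theorem \ref{theo:dom} holds for every irrational frequency. Is this still true for Liouville vectors when $d\geq2$? Does Theorem \ref{theo:ac} hold for Liouville frequencies?

\subsubsection{}
We did not control double resonances, and we make no claim about eigenfunctions. Under the assumptions of Theorem \ref{theo:ac}, does $H_x$ have pure point spectrum in $\{L>0\}$ for almost every $x$?

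\appendix

\section{An estimate from real algebraic geometry}\label{app}

Here we prove the decomposition used in Theorem \ref{thm:criterion}. In this appendix the constant $C$ depends only on $d$.

\begin{prop}\label{prop:algebraic}
Let $M$ be a matrix of complexity $R$ that has simple spectrum at some point, and let $\eta>0$. Then $N_M=N'+N''$, where $N'$ and $N''$ are positive measures with the following properties.
\begin{enumerate}[(a)]
\item $N'$ has a density of total variation at most $R^C/\eta$.
\item For every $\kappa>0$, there are at most $R^C$ intervals of length $2d\eta$ outside which $N''$ has mass at most $\kappa$.
\end{enumerate}
\end{prop}

We use effective quantifier elimination \cite[Chapter 14]{bpr}, in the following form. Consider a first-order formula over $\R$ with a bounded number of variables and atoms, involving polynomials of degree at most $D$. The set it defines is a Boolean combination of $D^{O(1)}$ polynomial inequalities of degree $D^{O(1)}$, where the exponents do not depend on the coefficients. In particular, a function of one variable defined by such a formula has a domain made of $D^{O(1)}$ points and open intervals, and it is analytic and monotone on each interval.

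\begin{proof}[Proof of Proposition \ref{prop:algebraic}]
Divide $\T^d$ into $2^d$ cubes with coordinates $s_i=\tan\pi(x_i-c_i)\in[-1,1]$, where $c_i\in\{0,1/2\}$. It suffices to treat one cube. There $dx=J(s)ds$ with $J=\prod_i(\pi(1+s_i^2))^{-1}\leq1$, and the entries of $M$ are rational functions of $s$.

Multiply $\det(E-M)$ and its principal minor at $e_0$ by the same power of $\prod_i(1+s_i^2)$. This gives polynomials $P(s,E)$ and $Q(s,E)$ of degree at most $R^C$. The discriminant $\mathcal D(s)$ of $P$ with respect to $E$ is a non-zero polynomial of degree at most $R^C$. Where $\mathcal D\neq0$, the ordered eigenvalues $E_a(s)$ are analytic. Their derivatives and their spectral weights $w_a\in[0,1]$ are given by
$$\partial_iE_a=-\frac{\partial_{s_i}P}{\partial_EP},\qquad w_a=\frac Q{\partial_EP},$$
evaluated at $(s,E_a(s))$. The contribution of the cube to $N_M$ is $\sum_a(E_a)_*(w_aJ\,ds)$.

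Let $N''$ be the part of this measure coming from the pairs $(a,s)$ such that $\abs{\partial_iE_a(s)}\leq\eta$ for all $i$. Let $N'$ be the rest.

\medskip

We first prove (a). Split $N'$ according to $a$ and to the first index $i$ for which $\abs{\partial_iE_a}>\eta$. Fix all coordinates other than $s_i$, in such a way that $\mathcal D$ does not vanish identically on the resulting segment, and remove the zeros of $\mathcal D$. On each of the at most $R^C$ remaining intervals, the graph of $E_a$ lies in one irreducible component of the plane curve $\{P=0\}$.

Put $\rho=w_aJ/\partial_iE_a$. The functions $\partial_jE_a\pm\eta$ for $j\leq i$, and the function $\partial_i\rho$ where it is defined, are rational expressions of degree at most $R^C$ in $(s_i,E_a)$. By B\'ezout's theorem, each of them either vanishes identically on the interval or has at most $R^C$ zeros there.

So, up to a finite set, the part of the segment under consideration consists of at most $R^C$ intervals on which $\abs{\partial_iE_a}>\eta$ and $\rho$ is monotone. On each of them $E_a$ is strictly monotone, and it pushes $w_aJ\,ds_i$ forward to a measure on an interval with density $\abs\rho\circ E_a^{-1}$. This density is monotone and bounded by $1/\eta$, so its total variation on $\R$ is at most $2/\eta$. Summing over the intervals, $a$ and $i$, and integrating over the other coordinates, we get (a).

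\medskip

We now prove (b). Choose $t>0$ so small that $\{\abs{\mathcal D}<t\}$ has measure at most $2^{-d}\kappa$. The set
$$Z=\big\{(s,E)\in[-1,1]^d\times\R:\ P=0,\ \abs{\mathcal D}\geq t,\ \abs{\partial_{s_i}P}\leq\eta\abs{\partial_EP}\text{ for all }i\big\}$$
is compact. Up to a mass $2^{-d}\kappa$, the part of $N''$ coming from our cube is carried by the projection $K$ of $Z$ to the $E$-axis.

For $E\in K$, let $s(E)$ be the lexicographically smallest point with $(s(E),E)\in Z$. Its coordinates are defined by first-order formulas whose size depends only on $d$. Hence $K$ is a union of at most $R^C$ points and open intervals, and on each interval all the functions $s_i(E)$ are analytic and monotone.

The eigenvalues are simple along the curve $s(E)$. So on each of these intervals we have $E=E_a(s(E))$ for a fixed $a$. Differentiating this identity gives
$$1=\sum_i\partial_iE_a\,s_i'(E)\leq\eta\sum_i\abs{s_i'(E)}.$$
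Each $s_i$ is monotone with values in $[-1,1]$. Integrating, we see that the interval has length at most $2d\eta$. This proves (b).
\end{proof}

\end{document}
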